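\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\Kbar}{{\overline K}}
\newcommand{\kbar}{{\overline k}}
\newcommand{\calG}{\mathcal G}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fz}{\mathfrak z}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Lie}{Lie}
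\DeclareMathOperator{\iso}{iso}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\begin{document}

\title{Sharp isogeny bounds for an abelian variety over extensions of growing degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G10; Secondary 14K02, 14L24}

\begin{abstract}
Fix an abelian variety $A$ of dimension $g$ over a number field $K$. By work of Masser and W\"ustholz, every member of the geometric isogeny class of $A$ that is defined over an extension of $K$ of degree $d$ has an isogeny to $A$ of degree at most polynomial in $d$. We determine the best exponent in this bound, for every $A$, in terms of the $\ell$-adic monodromy groups. When $A$ satisfies the Mumford--Tate conjecture, the exponent is given by a formula in the roots and weights of the Mumford--Tate group. If moreover the geometric endomorphism ring is $\ZZ$, it equals $2g/h$, where $h$ is the least Coxeter number of a simple factor of that group.
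\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Fix an abelian variety $A$ of dimension $g\geq 1$ over a number field $K$. Suppose that $B$ is an abelian variety over an extension of $K$ of degree at most $d$, and that $B$ is isogenous to $A$ over $\Kbar$. We want to know how large the minimal degree of an isogeny $B_\Kbar\to A_\Kbar$ can be. Write $\iso_A(d)$ for the supremum of these minimal degrees over all such $B$. The isogeny theorem of Masser and W\"ustholz \cite{MW93,MW95} implies that $\iso_A(d)$ grows at most polynomially, so the number
\[
\kappa_A:=\limsup_{d\to\infty}\frac{\log \iso_A(d)}{\log d}
\]
is finite. Bounds for $\iso_A(d)$ are an input to explicit open image theorems \cite{BL}. Read in the other direction, they are the lower bounds for Galois orbits needed for the Andr\'e--Pink conjecture \cite{Orr}. Richard and Yafaev \cite{RY} have proved polynomial bounds of the latter kind for generalized Hecke orbits.

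The best general estimates that we know of are those of Gaudron and R\'emond. They obtained the exponent $1024g^3$ in \cite{GR14} and lowered it substantially in \cite{GR23}. When $\End(A_\Kbar)=\ZZ$, for instance, \cite[Th\'eor\`eme~1.9]{GR23} says that an abelian variety isogenous to $A$ over a number field $L$ has an isogeny to $A$ of degree at most
\[
\big((7g)^{8g^2}D\max(1,h_F(A),\log D)\big)^{2g^2},
\]
with $D=[L:\QQ]$ and $h_F$ the stable Faltings height. This gives $\kappa_A\leq 2g^2$. For the order of the torsion subgroup of $A(L)$, the exact exponent was predicted by Hindry and Ratazzi \cite{HR}, and Le Fourn, Lombardo and Zywina \cite{LLZ} confirmed their prediction under the Mumford--Tate conjecture. In this paper we find the exact exponent for isogenies.

The answer involves two invariants of a connected reductive group $G\subseteq\GL_V$ in characteristic $0$. To define them, extend scalars to an algebraically closed field and write $\Lie G=\fs\oplus\fz$, with $\fs$ semisimple and $\fz$ the center. There is a decomposition
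\begin{equation}\label{E:decomp}
V\cong\bigoplus_{U,\chi}(U\otimes\chi)^{m(U,\chi)},
\end{equation}
where $U$ runs over the irreducible representations of $\fs$, including the trivial one, and $\chi$ runs over $\fz^*$. Let $\omega_U$ be the highest weight of $U$ and let $2\rho$ be the sum of the positive roots. Expand
\[
\Omega:=\sum_{U,\chi}m(U,\chi)\dim U\cdot\omega_U=\sum_\alpha x_\alpha\alpha
\qquad\text{and}\qquad 2\rho=\sum_\alpha y_\alpha\alpha
\]
in terms of the simple roots $\alpha$. The first invariant is
\[
\sigma(G):=\max_\alpha\, x_\alpha/y_\alpha .
\]

The second invariant comes from the center. Set $S_{U,j}:=\{\chi:m(U,\chi)\geq j\}$ for $j\geq1$. Given a basis $z=(z_1,\dots,z_r)$ of $\fz$ and $c\in\RR_{\geq0}^r$, assign the weight $\sum n_ic_i$ to the monomial $\prod z_i^{n_i}$. For a finite set $S\subseteq\fz^*$, let $\delta_{z,c}(S)$ be the least total weight of $|S|$ monomials that are linearly independent as functions on $S$. Put
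\[
\tau(G):=\sup_{z,\ c\neq0}\ \frac{1}{c_1+\dots+c_r}\sum_{U,j}\dim U\cdot\delta_{z,c}(S_{U,j}).
\]
We set $\sigma(G)=0$ if $\fs=0$ and $\tau(G)=0$ if $\fz=0$. Observe that $\tau(G)$ vanishes unless some $U$ occurs with two different characters $\chi$.

Our main theorem applies these definitions to the Mumford--Tate group $G_A$, acting on $H_1(A(\CC),\QQ)$ for a fixed embedding $\Kbar\subseteq\CC$.

\begin{thm}\label{T:main}
If $A$ satisfies the Mumford--Tate conjecture, then
\[
\kappa_A=\max\{\sigma(G_A),\tau(G_A)\}.
\]
Moreover, $d^{\kappa_A}\ll_A\iso_A(d)\ll_{A,\varepsilon}d^{\kappa_A+\varepsilon}$ for all $d\geq1$ and $\varepsilon>0$.
\end{thm}

We deduce this from Theorem~\ref{T:unconditional}, which needs no conjecture. It gives the same two inequalities for every $A$ and expresses $\kappa_A$ through the $\ell$-adic monodromy groups.

The formula becomes very simple when the endomorphism ring has the smallest possible center.

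\begin{thm}\label{T:coxeter}
Suppose that $A$ satisfies the Mumford--Tate conjecture and that $\End(A_\Kbar)$ has center $\ZZ$. Then $\kappa_A=2g/h$, where $h$ is the least Coxeter number of a simple factor of $(G_A)_\CC$.
\end{thm}

\begin{remark}
If $\End(A_\Kbar)=\ZZ$ and $g$ is odd or equal to $2$, then $G_A=\GSp_{2g}$ and the conjecture is known, cf.~\cite[Theorem~5.14]{Pink}. Thus $\kappa_A=1$, however large $g$ is. At the other extreme, Mumford's fourfolds \cite{Mum} have $h=2$ and $\kappa_A=4$. The invariant $\tau$ produces other values: we show in \S\ref{SS:CM} that $\kappa_A=3-2/g$ when $G_A$ is a torus of dimension $g+1$.
\end{remark}

The next two consequences are unconditional.

\begin{thm}\label{T:universal}
For every $A$, the number $\kappa_A$ is rational and at most $g$. It equals $g$ when $A$ is a power of an elliptic curve.
\end{thm}

\begin{thm}\label{T:gap}
Suppose that $\End(A_\Kbar)=\ZZ$. If $G_A=\GSp_{2g}$ and $A$ satisfies the Mumford--Tate conjecture, then $\kappa_A=1$. In every other case $\kappa_A\geq16/5$.
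\end{thm}

So for abelian varieties with $G_A=\GSp_{2g}$, the Mumford--Tate conjecture is equivalent to an isogeny estimate with an exponent below $16/5$.

\begin{remark}
Our constants depend on $A$ in a way that we do not make explicit. In particular, we say nothing about the dependence on the height, which \cite{GR23} also controls. The direction of the isogenies does not affect the exponent, as one sees by dualizing and using a polarization of $A$.
\end{remark}

\subsection{Notation}
\begin{itemize}
\item The letter $\ell$ is reserved for primes, and $\Gal_K:=\Gal(\Kbar/K)$. Finite extensions of $K$ are taken inside $\Kbar$.
\item The Tate module of $A$ is $T_\ell(A)$, and $V_\ell(A)$ is the $\QQ_\ell$-vector space it spans.
\item The notation $x\ll y$ means that $x\leq Cy$ with a constant $C>0$. Subscripts list the data on which $C$ may depend.
\end{itemize}

\subsection{Overview}
The facts about Galois images that we need are collected in \S\ref{S:background}. An isogeny $B\to A$ gives a lattice $\Lambda\subseteq T_\ell(A)$ for each $\ell$. The problem is to compare the size of the Galois orbit of $\Lambda$ with the index of $\Lambda$ in the smallest Galois stable lattice containing it.

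In \S\ref{S:filtrations} we solve a linear version of this problem, in which lattices are replaced by filtrations. This is the core of the paper, and it is valid for any representation of a reductive group. We start with a filtration that maximizes the relevant ratio and degenerate it so that it is invariant under a Borel subgroup. Unless it is then preserved by $\fs$, we twist it by a cocharacter until it is preserved by the nilradical of a parabolic subalgebra. The key point is that twisting does not lower the ratio. This comes from an inequality whose worst violation, being unique, would be invariant under all symmetries.

In \S\ref{S:large} and \S\ref{S:small} we return to lattices, first for all large primes at once and then for a fixed prime. The primes are combined in \S\ref{S:formula}, where we prove Theorem~\ref{T:main}. The remaining theorems are proved in \S\ref{S:computing}.

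\section{Background on Galois images}\label{S:background}

\subsection{Monodromy groups}
Let $\Gamma_\ell$ be the image of $\Gal_K$ in $\operatorname{Aut}(T_\ell(A))$. Its Zariski closures in $\GL_{V_\ell(A)}$ and $\GL_{T_\ell(A)}$ are denoted by $G_{A,\ell}$ and $\calG_{A,\ell}$. The identity component $G_{A,\ell}^\circ$ and its Lie algebra $\fg_{A,\ell}$ are unchanged by isogenies and by finite extensions of $K$.

\begin{prop}\label{P:basic}\leavevmode
\begin{enumerate}
\item The group $G^\circ_{A,\ell}$ is reductive, and the commutant of $\fg_{A,\ell}$ in $\End(V_\ell(A))$ is $\End(A_\Kbar)\otimes\QQ_\ell$.
\item The $K$-isogeny class of $A$ consists of finitely many $K$-isomorphism classes.
\item The group $\Gamma_\ell$ is open in $G_{A,\ell}(\QQ_\ell)$, and $G_{A,\ell}$ contains the scalars.
\item There is a finite Galois extension $K'/K$ such that every $G_{A_{K'},\ell}$ is connected and the image of $\Gal_{K'}$ in the product of its $\ell$-adic images has finite index.
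\end{enumerate}
\end{prop}
\begin{proof}
See \cite{Fal} for (i), \cite{Fal,Zar} for (ii), and \cite{Bog} for (iii). Serre \cite[no.~133]{Ser00}, \cite{Ser13} showed that over some finite extension all the groups are connected and the index in (iv) is $1$. Take for $K'$ its Galois closure.
\end{proof}

\begin{prop}[Pink {\cite[Theorem~5.10 and Corollary~5.11]{Pink}}]\label{P:pink}
Over $\overline\QQ_\ell$, the group $G^\circ_{A,\ell}$ is generated by the images of cocharacters whose weights on $V_\ell(A)$ lie in $\{0,1\}$. Its simple factors have type $A$, $B$, $C$ or $D$, and each of them acts by a sum of trivial and minuscule representations.
\end{prop}

The comparison isomorphism embeds $G^\circ_{A,\ell}$ in $(G_A)_{\QQ_\ell}$ \cite[Proposition~6.2]{Del}. The \emph{Mumford--Tate conjecture} for $A$ asserts that the two groups coincide for all $\ell$. It is enough that they coincide for one $\ell$ \cite[Theorem~4.3]{LP}.

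\subsection{Integral models}
Let $\ZZ_\ell^{\rm un}$ be the ring of integers of the maximal unramified extension of $\QQ_\ell$.

\begin{prop}\label{P:integral}
Suppose that $G_{A,\ell}$ is connected for all $\ell$.
\begin{enumerate}
\item For $\ell\gg_A1$, the group scheme $\calG_{A,\ell}$ is reductive and $G_{A,\ell}$ is quasi-split.
\item We have $[\calG_{A,\ell}(\ZZ_\ell):\Gamma_\ell]\ll_A1$.
\item There are finitely many reductive subgroups $\calG_1,\dots,\calG_s$ of $\GL_{2g,\ZZ}$ with the following property. For $\ell\gg_A1$, some basis of $T_\ell(A)\otimes\ZZ_\ell^{\rm un}$ identifies $\calG_{A,\ell}$ with one of the $\calG_i$ over $\ZZ_\ell^{\rm un}$.
\end{enumerate}
\end{prop}
\begin{proof}
For reductivity see \cite{LP,Win}. A reductive group over $\ZZ_\ell$ has a Borel subgroup by Lang's theorem and Hensel's lemma. Part (ii) is due to Zywina \cite{Zyw}, cf.~\cite[Theorem~2.8]{LLZ}, and (iii) is \cite[Proposition~2.10]{LLZ}.
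\end{proof}

\section{Bounds for filtrations}\label{S:filtrations}

Throughout this section, $V$ is a vector space of finite dimension $n\geq1$ over a field $k$.

\subsection{Filtrations}
A \emph{filtration} of $V$ is a function $a\colon V\to\RR\cup\{-\infty\}$, equal to $-\infty$ exactly at $0$, such that $V_t:=\{v:a(v)\leq t\}$ is a subspace for every $t\in\RR$. It has an \emph{adapted basis}, that is, a basis $e_1,\dots,e_n$ such that each $V_t$ is spanned by some of the $e_i$. The numbers $a_i:=a(e_i)$ are the \emph{weights} of $a$, and we put $\deg a:=\sum a_i$. Conversely, a basis and $n$ real numbers determine a filtration. An arbitrary basis $v_1,\dots,v_n$ satisfies
\begin{equation}\label{E:anybasis}
\deg a\leq a(v_1)+\dots+a(v_n).
\end{equation}
We write $a\geq0$ if all the weights are nonnegative. In this case
\begin{equation}\label{E:integral}
\deg a=\int_0^\infty(n-\dim V_t)\,dt.
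\end{equation}
Let $a^+$ be the filtration with $a^+(v)=\max(a(v),0)$ for $v\neq0$.

Any two filtrations have a common adapted basis. A filtration of a graded space is called \emph{graded} if it has an adapted basis of homogeneous vectors. Two graded filtrations have a common adapted basis of this kind.

The formula $a(X):=\max_{v\neq0}(a(Xv)-a(v))$ defines a filtration of $\End(V)$. In an adapted basis of $V$, we have $a(X)=\max\{a_i-a_j:X_{ij}\neq0\}$.

Let $\fm$ be a subspace of $\End(V)$ and fix a basis of $V$. A set $I\subseteq\{1,\dots,n\}^2$ is \emph{independent} for $\fm$ if the linear forms $X\mapsto X_{ij}$, with $(i,j)\in I$, are linearly independent on $\fm$.

\begin{lemma}\label{L:independent}
In a basis adapted to $a$, we have
\[
\deg(a|_\fm)=\max_{|I|=\dim\fm}\ \sum_{(i,j)\in I}(a_i-a_j)\qquad\text{and}\qquad
\deg(a^+|_\fm)=\max_I\sum_{(i,j)\in I}(a_i-a_j),
\]
where $I$ runs over independent sets. The second maximum is attained by a set $I$ with $a_i>a_j$ for all $(i,j)\in I$.
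\end{lemma}
\begin{proof}
Let $w$ be one of the filtrations $a$ and $a^+$ of $\End(V)$. The matrix units form an adapted basis; call their weights $w_{ij}$. Take a basis of $\fm$ adapted to $w$ and an independent set $I$ of size $\dim\fm$. A nonzero term in the corresponding determinant matches each basis vector with a position in $I$ where it has a nonzero entry. Hence $\sum_Iw_{ij}\leq\deg(w|_\fm)$.

Now order the positions by decreasing weight and take an echelon basis of $\fm$. Its pivots form an independent set $I$, and $\deg(w|_\fm)\leq\sum_Iw_{ij}$ by \eqref{E:anybasis}. This proves the first formula. For the second, note that every independent set extends to one of size $\dim\fm$, and that positions with $w_{ij}=0$ can be discarded.
\end{proof}

The following lemma is a form of Kempf's argument for the uniqueness of a worst one-parameter subgroup \cite{Kempf}. For torsion points, the invariance of a canonical extremal subspace plays a similar role in \cite[\S3]{LLZ}.

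\begin{lemma}\label{L:canonical}
Let $\mathcal C$ be a set of graded filtrations of a finite dimensional graded space $W$, and let $f\colon\mathcal C\to\RR$ be a function. Assume that for each homogeneous basis $e$, the weight vectors giving members of $\mathcal C$ form a closed convex cone $C_e$, on which $f$ induces a continuous, concave and positively homogeneous function $f_e$. Assume also that only finitely many pairs $(C_e,f_e)$ occur.

If $f$ takes a positive value, then it does so at a filtration that is fixed by every graded linear or semilinear automorphism of $W$ preserving $\mathcal C$ and $f$.
\end{lemma}
\begin{proof}
Let $\|b\|^2$ be the sum of the squares of the weights of $b$. The function $f(b)-\|b\|^2$ has a maximum on each $C_e$, and hence on $\mathcal C$ by the finiteness assumption. Scaling down a filtration with $f(b)>0$ shows that this maximum is positive. Two maximizers lie in a common cone $C_e$, where the function is strictly concave, so they are equal. The unique maximizer has the required properties.
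\end{proof}

\subsection{Lie algebras}
Let $\fg$ be a Lie subalgebra of $\End(V)$. For a filtration $a$ of $V$, put
\[
\fg_s:=\{X\in\fg:a(X)\leq s\},\qquad \fh(a):=\fg_0,\qquad \Phi(a):=\deg(a^+|_\fg).
\]
Thus $\fh(a)$ is the subalgebra of $\fg$ that preserves all the $V_t$. In the applications, $\ell^{\deg a}$ will be the index of a lattice and $\ell^{\Phi(a)}$ will estimate the size of its orbit.

\begin{definition}
A filtration $a$ is \emph{generating} if $V_0$ generates $V$ as a $\fg$-module. Let $\kappa(\fg)$ be the least number $\kappa\geq0$ such that
\[
\deg a\leq\kappa\,\Phi(a)
\]
for all generating filtrations $a$. A generating filtration is \emph{extremal} if $\deg a=\kappa(\fg)\Phi(a)>0$.
\end{definition}

\begin{lemma}\label{L:kappa}\leavevmode
\begin{enumerate}
\item The number $\kappa(\fg)$ exists and lies in a finite set of rational numbers that depends only on $n$. If it is positive, there is an extremal filtration with integer weights.
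\item Every extremal filtration satisfies $a\geq0$.
\item We have $\kappa(\fg)\leq\kappa(\fg\otimes k')$ for every field extension $k'/k$.
\item Let $\fl\subseteq M_n(\ZZ)$ be a Lie subring that is a direct summand as a group. Then $\kappa(\fl\otimes k)$ takes the same value for all algebraically closed fields $k$ whose characteristic is zero or sufficiently large.
\end{enumerate}
\end{lemma}
\begin{proof}
Replacing the weights $a_i$ of a generating filtration by $\max(a_i,0)$ leaves $V_0$ unchanged and does not increase $\Phi$. It strictly increases the degree if some weight is negative. This gives (ii), and shows that we need only consider $a\geq0$.

Choose a basis $e$ and a set $J$ such that the $e_j$ with $j\in J$ generate $V$. Consider the cone of weight vectors $a\in\RR^n_{\geq0}$ that vanish on $J$. Every generating filtration $a\geq0$ belongs to such a cone. By Lemma~\ref{L:independent}, $\Phi$ is a maximum of integral linear forms on this cone. It vanishes only at the origin, because $\Phi(a)=0$ makes $V_0$ a submodule and hence equal to $V$. So if the cone is nonzero, the ratio $\deg a/\Phi(a)$ attains its maximum there at an integral point. This maximum depends only on $J$ and on the collection of independent sets, and (i) follows. These data are unchanged by extending scalars, which gives (iii).

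For $\fg=\fl\otimes k$, the existence of a basis with prescribed data is a first order statement in the language of rings. Indeed, generation can be tested using products of fewer than $n$ elements of a fixed basis of $\fl$. There are finitely many such statements, so (iv) follows from the Lefschetz principle.
\end{proof}

We now prove the inequality on which everything else depends. Let $a$ be an extremal filtration and let
\[
W:=\bigoplus_tW_t,\qquad W_t:=V_t/V_{<t},
\]
be the associated graded space. We have $W_0=V_0$ by Lemma~\ref{L:kappa}(ii). An element $X\in\fg_s$ induces an endomorphism $X^{(s)}$ of $W$ of degree $s$, which is nonzero exactly when $a(X)=s$. Define
\[
\fm:=\bigoplus_{s>0}\{X^{(s)}:X\in\fg_s\}\subseteq\End(W).
\]

\begin{prop}[Key inequality]\label{P:key}
Suppose that $k$ is algebraically closed of characteristic $0$. For every graded filtration $b$ of $W$ that is nonpositive on $W_0$, we have
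\[
\deg b\leq\kappa(\fg)\deg(b|_\fm).
\]
\end{prop}
\begin{proof}
Let $\mathcal C$ be the set of these filtrations, and put $f(b):=\deg b-\kappa(\fg)\deg(b|_\fm)$. By Lemma~\ref{L:independent}, the assumptions of Lemma~\ref{L:canonical} hold. Suppose that $f$ takes a positive value. Then $f(b)>0$ for some $b\in\mathcal C$ that is fixed by the algebraic group of graded automorphisms of $W$ normalizing $\fm$.

In characteristic $0$, the Lie algebra of this group consists of the endomorphisms $Y$ of degree $0$ with $[Y,\fm]\subseteq\fm$. It contains $X^{(0)}$ for every $X\in\fh(a)$, since $[X^{(0)},Y^{(s)}]=[X,Y]^{(s)}$ for $Y\in\fg_s$. Therefore
\begin{equation}\label{E:free}
b(X^{(0)})\leq0\qquad\text{for all }X\in\fh(a).
\end{equation}

Lift a homogeneous basis of $W$ adapted to $b$ to a basis of $V$ adapted to $a$. Let $a_\epsilon$ be the filtration with weights $a_i+\epsilon b_i$ in this basis, where $\epsilon>0$. It is generating, because $b_i\leq0$ whenever $a_i=0$. For a fixed nonzero $X\in\fg$ with $a(X)=s$, the matrix of $X^{(s)}$ retains exactly the entries $X_{ij}$ with $a_i-a_j=s$. So for all small $\epsilon$ we have
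\[
a_\epsilon(X)=s+\epsilon\,b(X^{(s)}).
\]
Form a basis of $\fg$ from a basis of $\fh(a)$ and from lifts of a homogeneous basis of $\fm$ adapted to $b$. By \eqref{E:free}, the vectors of the first kind satisfy $a_\epsilon(X)\leq0$ for small $\epsilon$. Thus \eqref{E:anybasis} gives
\[
\Phi(a_\epsilon)\leq\Phi(a)+\epsilon\deg(b|_\fm).
\]
Since $\deg a_\epsilon=\deg a+\epsilon\deg b$, we obtain $\deg a_\epsilon-\kappa(\fg)\Phi(a_\epsilon)\geq\epsilon f(b)>0$. This contradicts the definition of $\kappa(\fg)$.
\end{proof}

\subsection{Reductive groups}
From now on $k$ has characteristic $0$, and $\fg=\fs\oplus\fz$ is the Lie algebra of a connected reductive group $G\subseteq\GL_V$. The rest of the section is devoted to the following theorem.

\begin{thm}\label{T:reductive}
We have $\kappa(\fg)\leq\max\{\sigma(G),\tau(G)\}$. Equality holds if $G$ is quasi-split.
\end{thm}

Until \S\ref{SS:proofreductive}, we assume that $k$ is algebraically closed and that $\kappa:=\kappa(\fg)$ is positive. Fix a Borel subgroup $B$ of $G$ and a maximal torus $T\subseteq B$.

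A cocharacter $\lambda$ of $T$ gives a grading $\fg=\bigoplus_j\fg^j$. A \emph{$\lambda$-grading} of $V$ is a decomposition $V=\bigoplus_{j\in\ZZ}V^j$ such that $\fg^iV^j\subseteq V^{i+j}$. It need not be the decomposition into weight spaces of $\lambda$. Superscripts will refer to gradings and subscripts to filtrations.

\begin{lemma}\label{L:borel}
There is an extremal filtration $a$ with one of the following properties.
\begin{enumerate}
\item We have $\fs\subseteq\fh(a)$.
\item For some nonzero dominant cocharacter $\lambda$ of $T\cap G^{\rm der}$, we have $\fh(a)\subseteq\fg^{\geq0}$, and $a$ is graded for a $\lambda$-grading of $V$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $R\subseteq\End(V)$ be the unital algebra generated by $\fg$. It is semisimple, and $G$ acts on it by conjugation. Start with any extremal filtration $a$. A basis of $V_0$ gives a surjection $R^r\to V$ of left $R$-modules. Let $N$ be its kernel and let $F_t$ be the preimage of $V_t$.

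Consider all triples $(N',(F'_t)_{t\geq0},(\fg'_s)_{s\geq0})$ of subspaces of $R^r$ and $\fg$ that have the same dimensions and inclusions as $(N,(F_t),(\fg_s))$ and that satisfy three conditions:
\begin{itemize}
\item $N'$ is a left submodule of $R^r$;
\item $F'_0$ contains the $r$ standard generators of $R^r$;
\item $\fg'_sF'_t\subseteq F'_{s+t}$ for all $s,t\geq0$.
\end{itemize}
These triples form a closed subvariety of a product of flag varieties. It is stable under conjugation by $G$, which fixes the standard generators. By Borel's fixed point theorem, the closure of the orbit of our triple contains a triple $(N',(F'_t),(\fg'_s))$ fixed by $B$.

Put $V':=R^r/N'$. For the primitive central idempotents $e$ of $R$, the functions $N'\mapsto\dim eN'$ are lower semicontinuous and have constant sum. They are thus constant on the orbit closure, which is connected. Hence $V'\cong V$ as a $\fg$-module.

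The subspaces $F'_t/N'$ define a generating filtration $a'\geq0$ of $V'$. By \eqref{E:integral} we have $\deg a'=\deg a$ and $\Phi(a')\leq\Phi(a)$, so $a'$ is extremal. Conjugation induces an action $*$ of $B$ on $V'$ that preserves $a'$ and satisfies
\[
x*(Xv)=(xXx^{-1})(x*v)\qquad(x\in B,\ X\in\fg,\ v\in V').
\]
In particular, $B$ normalizes $\fh(a')$, and so $\fh(a')+\Lie B$ is a subalgebra of $\fg$.

If this subalgebra is $\fg$, then $\fh(a')$ is an ideal with solvable quotient and (i) holds. Otherwise it is a proper parabolic subalgebra. It then equals $\fg^{\geq0}$ for a nonzero dominant cocharacter $\lambda$ of $T\cap G^{\rm der}$. The weight spaces of $\lambda$ for the action $*$ give the grading required in (ii).
\end{proof}

\begin{prop}\label{P:twist}
In case \textup{(ii)} of Lemma~\ref{L:borel}, we have $\kappa\leq\sigma(G)$.
\end{prop}
\begin{proof}
Keep $\lambda$ fixed. Among all pairs of an extremal filtration $a$ and a $\lambda$-grading that satisfy (ii), choose one for which $\fh:=\fh(a)$ has maximal dimension.

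\emph{Step 1: normalizing the grading.} We claim that, without changing $\fh$, we may assume that
\begin{equation}\label{E:normalized}
V_0\subseteq V^{\leq0}\qquad\text{and}\qquad V_0\cap V^0\text{ generates }V.
\end{equation}
For $p\in\ZZ$, let $M(p)$ be the submodule generated by $V_0\cap V^{\geq p}$. These graded submodules decrease from $V$ to $0$. By semisimplicity, $V':=\bigoplus_pM(p)/M(p+1)$ is isomorphic to $V$. Let $a'$ be the filtration for which $V'_t$ is the sum of the images of the spaces $V_t\cap M(p)$. Then $\deg a'=\deg a$, and $a'(X)\leq a(X)$ for all $X\in\fg$.

The image of $V_0\cap M(p)$ in $M(p)/M(p+1)$ lies in degrees at most $p$, and its part of degree $p$ generates this quotient. So $a'$ is generating. It is therefore extremal with $\Phi(a')=\Phi(a)$, and \eqref{E:integral} forces $\fh(a')=\fh$. Lowering the degrees on the $p$-th summand by $p$ gives a $\lambda$-grading of $V'$ that satisfies \eqref{E:normalized}.

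\emph{Step 2: applying the key inequality.} Put
\[
\nu:=-\sum_jj\dim V^j,\qquad \eta:=\sum_jj\dim(\fh\cap\fg^j).
\]
Choose a basis $(X_p)$ of $\fg$ adapted to $a$, with $X_p$ homogeneous of degree $j_p$. We have $\sum_pj_p=0$ because $G$ is reductive. Hence the sum of the $j_p$ with $X_p\notin\fh$ is $-\eta$.

The $\lambda$-grading passes to the space $W$ of Proposition~\ref{P:key}. Let $b$ be the filtration of $W$ whose weights are the degrees for this grading. It is nonpositive on $W_0$ by \eqref{E:normalized}, and $\deg b=-\nu$. The $X_p\notin\fh$ induce a basis of $\fm$ on which $b$ takes the values $j_p$, so $\deg(b|_\fm)\leq-\eta$. Proposition~\ref{P:key} now gives
\begin{equation}\label{E:nueta}
\nu\geq\kappa\eta.
\end{equation}

\emph{Step 3: twisting.} We show that $\fg^{>0}\subseteq\fh$. If not, let $\epsilon>0$ be the minimum of $a(X_p)/j_p$ over the $p$ with $j_p>0$ and $X_p\notin\fh$. Let $a''$ be the graded filtration with $a''(v)=a(v)-\epsilon j$ for $v\in V^j$. It is generating by \eqref{E:normalized}, and $\deg a''=\deg a+\epsilon\nu$.

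For $X\in\fg^j$ we have $a''(X)=a(X)-\epsilon j$. Since $\fh\subseteq\fg^{\geq0}$, it follows that $\fh\subseteq\fh(a'')\subseteq\fg^{\geq0}$. By the choice of $\epsilon$, we have $a''(X_p)\geq0$ for all $X_p\notin\fh$, with equality at least once. Thus $\fh(a'')$ is strictly larger than $\fh$, and $\Phi(a'')\leq\Phi(a)+\epsilon\eta$. By \eqref{E:nueta}, the filtration $a''$ is extremal. This contradicts the maximality of $\dim\fh$.

So $\fg^{>0}\subseteq\fh\subseteq\fg^{\geq0}$, and consequently $\eta=\langle2\rho,\lambda\rangle>0$.

\emph{Step 4: bounding $\nu$.} Let $D$ be the operator that acts on $V^j$ by $j$, and let $H\in\fs\cap\fg^0$ be the derivative of $\lambda$. The operator $D-H$ is diagonalizable and commutes with $\fg$. So $V$ is a direct sum of graded irreducible submodules $U\otimes\chi$, on each of which $D=H+u$ for a rational number $u$.

Each summand has a nonzero vector of degree $0$, because $V^0$ generates $V$. Hence $\langle\omega_U,\lambda\rangle+u\geq0$. As $H$ has trace $0$ on $U$, the trace of $-D$ on the summand is $-u\dim U\leq\langle\omega_U,\lambda\rangle\dim U$. Summing, we get $\nu\leq\langle\Omega,\lambda\rangle$. Since $\lambda$ is dominant, \eqref{E:nueta} yields
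\[
\kappa\langle2\rho,\lambda\rangle\leq\langle\Omega,\lambda\rangle\leq\sigma(G)\langle2\rho,\lambda\rangle.\qedhere
\]
\end{proof}

\begin{remark}
There are parallels here with K-stability. The ratio $\Phi(a)/\deg a$ resembles the thresholds of basis type divisors introduced by Fujita and Odaka \cite{FO}, and twisting a filtration by a cocharacter is a standard operation in that subject, cf.~\cite{Li}. No result from that theory is used.
\end{remark}

\subsection{The center}\label{SS:center}
A basis $z$ of $\fz$ with nonnegative weights defines a filtration $c\geq0$ of $\fz$. Let $P$ be the symmetric algebra of $\fz$, viewed as the ring of polynomial functions on $\fz^*$. Let $P_t$ be the span of the monomials of weight at most $t$; it depends only on the filtration. For a finite set $S\subseteq\fz^*$, let $H_c(S,t)$ be the dimension of the image of $P_t$ in $k^S$. Choosing monomials greedily, in order of weight, shows that
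\[
\delta_{z,c}(S)=\int_0^\infty\big(|S|-H_c(S,t)\big)\,dt.
\]
We may therefore write $\Delta(c):=\sum_{U,j}\dim U\cdot\delta_{z,c}(S_{U,j})$, so that $\tau(G)=\sup\Delta(c)/\deg c$.

In the definition of $\delta_{z,c}(S)$, monomials with all exponents less than $|S|$ suffice. So in each basis $\Delta$ is a minimum of linear forms, and only finitely many such functions occur. Lemma~\ref{L:canonical} thus applies to $\Delta(c)-\tau'\deg c$ for any real $\tau'$, with $\fz$ trivially graded. As in Lemma~\ref{L:kappa}(iv), we also see that $\tau(G)$ is unchanged by an extension of algebraically closed fields.

\begin{prop}\label{P:center}
In case \textup{(i)} of Lemma~\ref{L:borel}, we have $\kappa\leq\tau(G)$.
\end{prop}
\begin{proof}
Put $c:=a^+|_\fz$. Since $\fs\subseteq\fh(a)$, we have $\Phi(a)=\deg c$. Write $V=\bigoplus_UU\otimes M_U$, where $\fz$ acts diagonalizably on each $M_U$. Then $V_t=\bigoplus_UU\otimes M_{U,t}$ for certain subspaces $M_{U,t}$. The space $M_{U,0}$ generates $M_U$ over $P$, and $P_tM_{U,0}\subseteq M_{U,t}$.

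Fix $U$ and a basis $v_1,\dots,v_q$ of $M_{U,0}$. The cyclic module
\[
(Pv_1+\dots+Pv_i)/(Pv_1+\dots+Pv_{i-1})
\]
is isomorphic to $k^{S_i}$ for a finite set $S_i\subseteq\fz^*$, with $v_i$ corresponding to the function $1$. Each $\chi$ lies in exactly $m(U,\chi)$ of the $S_i$, and
\[
\dim M_{U,t}\geq\sum_iH_c(S_i,t).
\]
The number $H_c(S,t)$ is the rank of the family of evaluations at the points of $S$, viewed as linear forms on $P_t$. It is therefore submodular:
\[
H_c(S\cup S',t)+H_c(S\cap S',t)\leq H_c(S,t)+H_c(S',t).
\]
Repeatedly replace two incomparable sets $S_i$ by their union and their intersection. This terminates, since $\sum|S_i|^2$ increases. At the end the sets are nested, so up to empty sets they are the $S_{U,j}$. Hence $\dim M_{U,t}\geq\sum_jH_c(S_{U,j},t)$. By \eqref{E:integral}, we conclude that $\deg a\leq\Delta(c)\leq\tau(G)\Phi(a)$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:reductive}}\label{SS:proofreductive}
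For the upper bound we may assume, by Lemma~\ref{L:kappa}(iii), that $k$ is algebraically closed and that $\kappa(\fg)>0$. The bound then follows from Lemma~\ref{L:borel} and Propositions~\ref{P:twist} and~\ref{P:center}.

Now suppose that $G$ is quasi-split over $k$, and choose $T\subseteq B$ defined over $k$. We use that a Galois invariant filtration of $V_\kbar$ descends to $V$.

We first show that $\kappa(\fg)\geq\sigma(G)$, assuming $\fs\neq0$. Take a simple root $\alpha$ with $x_\alpha/y_\alpha=\sigma(G)$. Let $\lambda$ be a cocharacter of $T\cap G^{\rm der}$ that is a positive multiple of the sum of the Galois conjugates of the fundamental coweight dual to $\alpha$. Since $\Omega$ and $\rho$ are Galois invariant, $\langle\Omega,\lambda\rangle=\sigma(G)\langle2\rho,\lambda\rangle$.

In the $U$-isotypic part of $V_\kbar$, give the weight $\langle\omega_U,\lambda\rangle-j$ to the vectors on which $\lambda$ acts with weight $j$. The resulting filtration $a$ is Galois invariant. It is generating because $V_0$ contains all highest weight vectors. Its degree is $\langle\Omega,\lambda\rangle$. We have $a(X)=-j$ for nonzero $X\in\fg^j$, so $\Phi(a)=\langle2\rho,\lambda\rangle$. Thus $\kappa(\fg)\geq\sigma(G)$.

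Finally, take any $\tau'$ with $0\leq\tau'<\tau(G)$. By Lemma~\ref{L:canonical}, there is a Galois invariant filtration $c\geq0$ of $\fz_\kbar$ with $\Delta(c)>\tau'\deg c$. Let $M\subseteq V$ be the subspace fixed by the unipotent radical of $B$. A representation of $T$ over $k$ is determined by its character. So $M=\bigoplus_{j\geq1}M_j$, where $M_j$ contains exactly once each character of $T$ that has multiplicity at least $j$ in $M$. As $k$ is infinite, there is a vector $v_j\in M_j$ whose components for these characters are all nonzero.

Let $V_0$ be the $\fs$-module generated by the $v_j$, and define a filtration $a\geq0$ by $V_t:=P_tV_0$. Over $\kbar$, there is an isomorphism $V_\kbar\cong\bigoplus_{U,j}U\otimes\kbar^{S_{U,j}}$ that identifies $V_0$ with $\bigoplus_{U,j}U\otimes1$. Hence $a$ is generating and $\deg a=\Delta(c)$. We also have $\fs\subseteq\fh(a)$ and $a|_\fz\leq c$, so $\Phi(a)\leq\deg c$. Therefore $\kappa(\fg)>\tau'$, and it follows that $\kappa(\fg)\geq\tau(G)$. \qed

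\section{Lattices in the Tate module: large primes}\label{S:large}

We return to the abelian variety $A$ and define
\[
\kappa_{A,\ell}:=\kappa(\fg_{A,\ell}),
\]
using filtrations of $V_\ell(A)$ over $\QQ_\ell$. By Lemma~\ref{L:kappa}(i), these numbers take finitely many values.

In this section and the next, we assume that all the groups $G_{A,\ell}$ are connected, and we put $n=2g$. For a lattice $\Lambda\subseteq V_\ell(A)$, let $o(\Lambda)$ be the cardinality of its orbit under $\Gamma_\ell$. Let $\widetilde\Lambda$ be the sum of the lattices in this orbit. It is the smallest $\Gamma_\ell$-stable lattice containing $\Lambda$.

Every lattice contained in $T_\ell(A)$ has the form
\[
\Lambda(e,a):=\bigoplus_{i=1}^n\ell^{a_i}\ZZ_\ell\,e_i
\]
for a basis $e$ of $T_\ell(A)$ and integers $a_i\geq0$. An automorphism $\gamma$ of $T_\ell(A)$ stabilizes this lattice if and only if its matrix in the basis $e$ satisfies
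\begin{equation}\label{E:stabilizer}
\gamma_{ij}\in\ell^{a_i-a_j}\ZZ_\ell\qquad\text{whenever }a_i>a_j.
\end{equation}

\begin{thm}\label{T:large}
Let $\ell\gg_A1$. Every lattice $\Lambda$ with $\widetilde\Lambda=T_\ell(A)$ satisfies
\[
[T_\ell(A):\Lambda]\ll_Ao(\Lambda)^{\kappa_{A,\ell}}.
\]
\end{thm}

\subsection{The special fiber}
Take $\ell$ large enough for Proposition~\ref{P:integral}. Put $\calG:=\calG_{A,\ell}$, and let $\bar\fg\subseteq\End(A[\ell])$ be the Lie algebra of $\calG_{\FF_\ell}$. Since $\calG$ is smooth, $\bar\fg$ is the reduction of $\Lie\calG$.

\begin{lemma}\label{L:fiber}
For $\ell\gg_A1$, we have $\kappa(\bar\fg)\leq\kappa_{A,\ell}$, and every $\bar\fg$-submodule of $A[\ell]$ is stable under $\Gamma_\ell$.
\end{lemma}
\begin{proof}
Let $\calG_i$ be the model of $\calG$ given by Proposition~\ref{P:integral}(iii), and put $\fl:=\Lie\calG_i\subseteq M_n(\ZZ)$. There are finitely many possibilities for $\fl$. So for $\ell\gg_A1$, Lemma~\ref{L:kappa} gives
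\[
\kappa(\bar\fg)\leq\kappa(\fl\otimes\overline\FF_\ell)=\kappa(\fl\otimes\overline\QQ_\ell)=\kappa(\fg_{A,\ell}\otimes\overline\QQ_\ell).
\]
The last number equals $\kappa_{A,\ell}$ by Theorem~\ref{T:reductive}, because $G_{A,\ell}$ is quasi-split.

For large $\ell$, the unital ring generated by $\fl$ has index prime to $\ell$ in its saturation in $M_n(\ZZ)$. The $\ZZ_\ell$-algebra $R$ generated by $\Lie\calG$ is then saturated in $\End(T_\ell(A))$, as this can be checked over $\ZZ_\ell^{\rm un}$. Since $G_{A,\ell}$ is connected, its $\QQ_\ell$-points lie in $R\otimes\QQ_\ell$. Hence $\Gamma_\ell\subseteq R$, which proves the second assertion.
\end{proof}

The next lemma adapts the argument of \cite[Lemma~2.12]{LLZ} to stabilizers of flags.

\begin{lemma}\label{L:count}
Let $\ell\gg_A1$, and let $H\subseteq\calG_{\FF_\ell}$ be the stabilizer of a flag in $A[\ell]$. Then
\[
[\calG(\FF_\ell):H(\FF_\ell)]\gg_A\ell^{\dim\bar\fg-\dim H}.
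\]
\end{lemma}
\begin{proof}
Over $\overline\FF_\ell$, and in a suitable basis, $H$ is cut out by the equations of one of the $\calG_i$ together with linear equations. By B\'ezout's theorem, its number of geometric components is bounded in terms of $A$. A smooth connected linear algebraic group of dimension $r$ over $\FF_\ell$ has between $(\ell-1)^r$ and $(\ell+1)^r$ rational points \cite[Lemma~3.5]{Nori}. Apply this to $\calG_{\FF_\ell}$ and to the reduced identity component of $H$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:large}}
Write $\Lambda=\Lambda(e,a)$. Let $\bar a$ be the filtration of $A[\ell]$ with weights $a_i$ on the reduction of $e$. Its subspace of weight at most $0$ is the image of $\Lambda$. This image generates $A[\ell]$ under $\Gamma_\ell$, and hence under $\bar\fg$ by Lemma~\ref{L:fiber}. The same lemma now gives
\begin{equation}\label{E:largeineq}
a_1+\dots+a_n\leq\kappa_{A,\ell}\,\Phi(\bar a).
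\end{equation}
By Lemma~\ref{L:independent}, we have $\Phi(\bar a)=\sum_{(i,j)\in I}(a_i-a_j)$ for a set $I$ that is independent for $\bar\fg$ and on which $a_i>a_j$. For $m\geq0$, let $n_m$ be the number of $(i,j)\in I$ with $a_i-a_j>m$. Then $\sum_mn_m=\Phi(\bar a)$.

We count along the congruence filtration, as is done for torsion points in \cite[\S4]{LLZ}. Let $\Sigma$ be the stabilizer of $\Lambda$ in $\Pi_0:=\calG(\ZZ_\ell)$, and let $\Pi_m$ be the kernel of reduction modulo $\ell^m$. For $m\geq1$, smoothness implies that $1+\ell^mX\mapsto X\bmod\ell$ identifies $\Pi_m/\Pi_{m+1}$ with $\bar\fg$. By \eqref{E:stabilizer}, the image of $\Sigma\cap\Pi_m$ satisfies $X_{ij}=0$ whenever $a_i-a_j>m$. It thus has index at least $\ell^{n_m}$.

The image of $\Sigma$ in $\Pi_0/\Pi_1=\calG(\FF_\ell)$ lies in the stabilizer $H$ of the flag of $\bar a$. We have $\dim H\leq\dim\Lie H\leq\dim\bar\fg-n_0$. So this image has index $\gg_A\ell^{n_0}$ by Lemma~\ref{L:count}.

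Multiplying these indices and using Proposition~\ref{P:integral}(ii), we find that
\[
o(\Lambda)\gg_A[\Pi_0:\Sigma]\gg_A\ell^{\Phi(\bar a)}.
\]
The theorem follows from \eqref{E:largeineq}. \qed

\section{Lattices in the Tate module: a fixed prime}\label{S:small}

At the remaining primes $\calG_{A,\ell}$ may be singular, and we use compactness in place of the special fiber. By Proposition~\ref{P:basic}(iii), $\Gamma_\ell$ is a compact $\ell$-adic Lie group with Lie algebra $\fg:=\fg_{A,\ell}$. Let $r$ be its dimension and $\mu$ its Haar probability measure.

\begin{thm}\label{T:small}
Let $\ell$ be any prime. Every lattice $\Lambda$ with $\widetilde\Lambda=T_\ell(A)$ satisfies
\[
[T_\ell(A):\Lambda]\ll_{A,\ell}o(\Lambda)^{\kappa_{A,\ell}}.
\]
\end{thm}
\begin{proof}
For $J\subseteq\{1,\dots,n\}$, let $\mathcal B_J$ be the set of bases $e$ of $T_\ell(A)$ such that the $e_j$ with $j\in J$ generate $T_\ell(A)$ over $\ZZ_\ell[\Gamma_\ell]$. By Nakayama's lemma, this condition depends only on $e$ modulo $\ell$, so $\mathcal B_J$ is compact. For the same reason, each lattice in the theorem equals $\Lambda(e,a)$ for some $J$, some $e\in\mathcal B_J$ and some $a$ vanishing on $J$. It is therefore enough to fix $J$ and $e^\circ\in\mathcal B_J$, and to prove the bound uniformly for $e$ near $e^\circ$.

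Let $I$ be a set of off-diagonal positions that is independent for $\fg$ in the basis $e^\circ$. Write $\gamma^e_{ij}$ for the entries of $\gamma\in\Gamma_\ell$ in the basis $e$. The analytic map $(e,\gamma)\mapsto(\gamma^e_{ij})_{(i,j)\in I}$ has surjective derivative with respect to $\gamma$ at $(e^\circ,1)$. Adjoin $r-|I|$ analytic functions of $\gamma$ that vanish at $1$, so as to obtain a map $F$ to $\QQ_\ell^r$ for which this derivative is invertible.

Apply the inverse function theorem to $(e,\gamma)\mapsto(e,F(e,\gamma))$. It gives a neighborhood $\mathcal U$ of $e^\circ$ and an open subgroup $\Gamma'\subseteq\Gamma_\ell$ such that, for $e\in\mathcal U$, the map $F(e,\cdot)$ embeds $\Gamma'$ in $\ZZ_\ell^r$. After shrinking $\mathcal U$ and $\Gamma'$, its Jacobian has constant absolute value. So there is a constant $C$ with
\begin{equation}\label{E:measure}
\mu\{\gamma\in\Gamma':\gamma^e_{ij}\in\ell^{w_{ij}}\ZZ_\ell\text{ for all }(i,j)\in I\}\leq C\,\ell^{-\sum_Iw_{ij}}
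\end{equation}
for all $e\in\mathcal U$ and all integers $w_{ij}\geq0$. There are finitely many sets $I$, so we can use the same $\mathcal U$, $\Gamma'$ and $C$ for all of them.

Now let $\Lambda=\Lambda(e,a)$ with $e\in\mathcal U$ and with $a$ vanishing on $J$. The filtration $a^\circ$ of $V_\ell(A)$ with weights $a_i$ in the basis $e^\circ$ is generating, because $G_{A,\ell}$ is connected. Hence $\sum a_i\leq\kappa_{A,\ell}\Phi(a^\circ)$. Choose a set $I$ that computes $\Phi(a^\circ)$ as in Lemma~\ref{L:independent}. By \eqref{E:stabilizer} and \eqref{E:measure}, the orbit of $\Lambda$ under $\Gamma'$ has at least $\mu(\Gamma')C^{-1}\ell^{\Phi(a^\circ)}$ elements. The theorem follows.
\end{proof}

We next show that the exponent in Theorem~\ref{T:small} cannot be lowered.

\begin{prop}\label{P:sharp}
Suppose that $\kappa_{A,\ell}>0$. There are an integer $q>1$ and lattices $\Lambda_m\subseteq T_\ell(A)$, for $m\geq0$, such that
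\[
o(\Lambda_m)\ll_{A,\ell}q^m\qquad\text{and}\qquad[\widetilde\Lambda_m:\Lambda_m]\gg_{A,\ell}q^{m\kappa_{A,\ell}}.
\]
\end{prop}
\begin{proof}
By Lemma~\ref{L:kappa}, there is an extremal filtration $a$ with integer weights $a_i\geq0$. Choose a basis $e$ of $T_\ell(A)$ adapted to $a$. Put $\Lambda_m:=\Lambda(e,ma)$ and $q:=\ell^{\Phi(a)}$. Each $\widetilde\Lambda_m$ contains the $\ZZ_\ell[\Gamma_\ell]$-module generated by the $e_i$ with $a_i=0$. This module is a lattice, since $a$ is generating, and it does not depend on $m$. Hence
\[
[\widetilde\Lambda_m:\Lambda_m]\gg_{A,\ell}\ell^{m\deg a}=q^{m\kappa_{A,\ell}}.
\]

Let $X_1,\dots,X_r$ be a basis of $\fg$ adapted to $a$. After multiplying it by a large power of $\ell$, the $X_p$ have entries in $\ell^2\ZZ_\ell$, and $(t_p)\mapsto\exp(\sum t_pX_p)$ is an embedding $\ZZ_\ell^r\to\Gamma_\ell$ that multiplies measures by a constant. If $t_p\in\ell^{ma^+(X_p)}\ZZ_\ell$ for all $p$, then $\sum t_pX_p$ lies in $\ell^2\End(\Lambda_m)$, and so its exponential stabilizes $\Lambda_m$. The stabilizer of $\Lambda_m$ thus has measure $\gg_{A,\ell}\ell^{-m\Phi(a)}=q^{-m}$.
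\end{proof}

\section{A formula for $\kappa_A$}\label{S:formula}

We now drop the connectedness assumption.

\begin{thm}\label{T:unconditional}
For every nonzero abelian variety $A$ over a number field, we have
\[
\kappa_A=\max_\ell\kappa_{A,\ell}\qquad\text{and}\qquad d^{\kappa_A}\ll_A\iso_A(d)\ll_{A,\varepsilon}d^{\kappa_A+\varepsilon}.
\]
Moreover, $\kappa_{A,\ell}\leq\max\{\sigma(G^\circ_{A,\ell}),\tau(G^\circ_{A,\ell})\}$ for all $\ell$, with equality for all but finitely many $\ell$.
\end{thm}
\begin{proof}
The last assertion follows from Theorem~\ref{T:reductive} and Proposition~\ref{P:integral}(i). Put $\xi:=\max_\ell\kappa_{A,\ell}$. It remains to prove the two inequalities with $\xi$ in place of $\kappa_A$. Let $K'$ be as in Proposition~\ref{P:basic}(iv). In this proof, $\Gamma_\ell$, $o(\Lambda)$ and $\widetilde\Lambda$ are formed with $\Gal_{K'}$.

We begin with the upper bound. Let $B$ be an abelian variety over a finite extension $L/K$ that is geometrically isogenous to $A$. All homomorphisms from $B$ to $A$ are defined over $L(A[3],B[3])$ \cite[Theorem~2.4]{Sil}, and the degree of this field over $L$ is bounded in terms of $g$. We may thus assume that there is an isogeny $\varphi\colon B\to A_L$. Put $\Lambda_\ell:=\varphi(T_\ell(B))$.

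As $\Gal_{K'}$ is normal in $\Gal_K$, the lattices $\widetilde\Lambda_\ell\subseteq T_\ell(A)$ are stable under both $\Gal_{K'}$ and $\Gal_L$. They are therefore stable under $\Gal_{K_1}$, where $K_1:=K'\cap L$. So they are the images of the Tate modules under an isogeny $A'\to A_{K_1}$ defined over $K_1$. The isogeny $\varphi$ factors through an isogeny $B\to A'_L$ of degree
\[
N:=\prod_\ell[\widetilde\Lambda_\ell:\Lambda_\ell].
\]
By Proposition~\ref{P:basic}(ii), there are only finitely many possible pairs $(K_1,A')$ up to isomorphism. In particular, some isogeny $A'\to A_{K_1}$ has degree $\ll_A1$, and it suffices to bound $N$.

Apply Theorems~\ref{T:large} and~\ref{T:small} to the finitely many $A'_{K'}$. We obtain a constant $C\geq1$, depending only on $A$, such that $[\widetilde\Lambda_\ell:\Lambda_\ell]\leq C\,o(\Lambda_\ell)^\xi$ for all $\ell$. The family $(\Lambda_\ell)_\ell$ is fixed by $\Gal_{K'L}$, so its orbit under $\Gal_{K'}$ has at most $[L:K]$ elements. Proposition~\ref{P:basic}(iv) then gives $\prod_\ell o(\Lambda_\ell)\ll_A[L:K]$. Hence
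\[
N\ll_A[L:K]^\xi\prod_{\ell\mid N}C.
\]
For $0<\theta<1$, only finitely many primes have $\ell^\theta<C$, so the last product is $\ll_{A,\theta}N^\theta$. Thus $N\ll_{A,\theta}[L:K]^{\xi/(1-\theta)}$, and taking $\theta$ small proves the upper bound.

For the lower bound we may assume that $\xi>0$. Fix $\ell$ with $\kappa_{A,\ell}=\xi$, and take $q$ and $\Lambda_m$ as in Proposition~\ref{P:sharp}. Let $L_m/K'$ be the extension corresponding to the stabilizer of $\Lambda_m$. Then $[L_m:K]\leq C'q^m$, where $C'$ depends only on $A$. Over $L_m$, there is an isogeny $\varphi\colon B_m\to A_{L_m}$ with $\varphi(T_\ell(B_m))=\Lambda_m$.

Let $\psi$ be any isogeny from $B_m$ to $A$ over $\Kbar$. The element $u:=\psi\varphi^{-1}$ of $\End(A_\Kbar)\otimes\QQ$ commutes with $\Gamma_\ell$, by Proposition~\ref{P:basic}(i) and connectedness. So $u^{-1}T_\ell(A)$ is a $\Gamma_\ell$-stable lattice containing $\Lambda_m$, and
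\[
\deg\psi\geq[u^{-1}T_\ell(A):\Lambda_m]\geq[\widetilde\Lambda_m:\Lambda_m]\gg_Aq^{m\xi}.
\]
Given $d\geq C'$, take the largest $m$ with $C'q^m\leq d$. This shows that $\iso_A(d)\gg_Ad^\xi$. For $d<C'$ the bound is trivial.
\end{proof}

\begin{remark}
If $B$ is already isogenous to $A$ over $L$, then the isogeny of degree $\ll_{A,\varepsilon}[L:K]^{\kappa_A+\varepsilon}$ constructed above is defined over $L$. Since $B_m$ is isogenous to $A$ over $L_m$, the number $\kappa_A$ is also the optimal exponent for $L$-rational isogenies.
\end{remark}

\subsection{Proof of Theorem~\ref{T:main}}
By assumption, $G^\circ_{A,\ell}=(G_A)_{\QQ_\ell}$ for every $\ell$. The invariants $\sigma$ and $\tau$ do not depend on the algebraically closed field used to compute them, cf.~\S\ref{SS:center}. So Theorem~\ref{T:unconditional} shows that $\kappa_{A,\ell}\leq\max\{\sigma(G_A),\tau(G_A)\}$, with equality for large $\ell$, and the result follows. \qed

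\section{Computing the exponent}\label{S:computing}

\subsection{Minuscule weights}
The Coxeter number enters through the following computation.

\begin{lemma}\label{L:minuscule}
Let $\omega=\sum x_p\alpha_p$ be a minuscule weight of an irreducible root system of classical type with Coxeter number $h$, and write $2\rho=\sum y_p\alpha_p$. Then $\max_px_p/y_p=1/h$. The representation with highest weight $\omega$ has dimension at least $h$.
\end{lemma}
\begin{proof}
We use the tables in \cite[Chapter~VI]{Bou}. In each case, the maximum is attained at the node that corresponds to $\omega$.
\begin{itemize}
\item For $A_{n-1}$, we have $h=n$ and $y_p=p(n-p)$. The weight $\omega_k$ has dimension $\binom nk$ and $x_p=\min(p,k)(n-\max(p,k))/n$.
\item For $B_n$, we have $h=2n$ and $y_p=p(2n-p)$. The weight $\omega_n$ has dimension $2^n$ and $x_p=p/2$.
\item For $C_n$, we have $h=2n$, $y_p=p(2n-p+1)$ for $p<n$, and $y_n=n(n+1)/2$. The weight $\omega_1$ has dimension $2n$ and $x=(1,\dots,1,\frac12)$.
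\item For $D_n$, we have $h=2n-2$, $y_p=p(2n-p-1)$ for $p\leq n-2$, and $y_{n-1}=y_n=n(n-1)/2$. The weight $\omega_1$ has dimension $2n$ and $x=(1,\dots,1,\frac12,\frac12)$. The weight $\omega_n$ has dimension $2^{n-1}$ and $x=(\frac12,\frac22,\dots,\frac{n-2}2,\frac{n-2}4,\frac n4)$. The case of $\omega_{n-1}$ is symmetric.\qedhere
\end{itemize}
\end{proof}

In the next three subsections, $G$ denotes $G^\circ_{A,\ell}$ over $\overline\QQ_\ell$ and $V:=V_\ell(A)\otimes\overline\QQ_\ell$.

\subsection{Proof of Theorem~\ref{T:coxeter}}
Suppose that $\End(A_\Kbar)$ has center $\ZZ$. By Proposition~\ref{P:basic}(i), the commutant of $G$ is a matrix algebra. So only one pair $(U,\chi)$ occurs in \eqref{E:decomp}. Hence $\tau(G)=0$ and $\Omega=2g\,\omega_U$. We have $\fs\neq0$, since otherwise $\End(A_\Kbar)$ would have rank $4g^2$, which is impossible in characteristic $0$.

The representation $U$ of $\fs$ is faithful. By Proposition~\ref{P:pink}, it is a tensor product of minuscule representations, one for each simple factor. Lemma~\ref{L:minuscule} now gives
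\begin{equation}\label{E:coxeter}
\max\{\sigma(G),\tau(G)\}=2g/h_\ell,
\end{equation}
where $h_\ell$ is the least Coxeter number of a simple factor of $G$. So far no conjecture has been used. The Mumford--Tate conjecture gives $h_\ell=h$ for all $\ell$, and we conclude by Theorem~\ref{T:unconditional}. \qed

\subsection{Proof of Theorem~\ref{T:universal}}
The rationality of $\kappa_A$ follows from Theorem~\ref{T:unconditional} and Lemma~\ref{L:kappa}(i). Every Coxeter number is at least $2$, so Proposition~\ref{P:pink} and Lemma~\ref{L:minuscule} give $\sigma(G)\leq(\dim V)/2=g$. We now show that $\tau(G)\leq g$.

By Proposition~\ref{P:pink}, there is a basis $z_1,\dots,z_r$ of $\fz$ and there are $X_i\in\fs$ such that the eigenvalues of $z_i+X_i$ on $V$ lie in $\{0,1\}$. Let $S$ be one of the sets $S_{U,j}$, and fix an eigenvalue $x$ of $X_i$ on $U$. Then $\chi(z_i)\in\{-x,1-x\}$ for all $\chi\in S$. So each $z_i$ takes at most two values on $S$.

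Order the monomials lexicographically, with $z_1<\dots<z_r$. Call a monomial \emph{standard} if, as a function on $S$, it is not a linear combination of smaller monomials. There are $|S|$ standard monomials. They are squarefree, and their divisors are again standard. Hence each $z_i$ divides at most $|S|/2$ of them.

A filtration $c\geq0$ of $\fz$ has an adapted basis $z'$ such that $z'_i-z_i$ lies in the span of $z_1,\dots,z_{i-1}$. Substituting $z'$ for $z$ in a monomial only adds smaller monomials. So the standard monomials remain independent on $S$ after this substitution, and $\delta_{z',c}(S)\leq\frac12|S|\deg c$. Since $\sum_{U,j}\dim U\cdot|S_{U,j}|=2g$, we get $\tau(G)\leq g$. Theorem~\ref{T:unconditional} then gives $\kappa_A\leq g$.

Finally, let $A=E^g$ for an elliptic curve $E$. If $E$ has no complex multiplication, then $G=\GL_2$, and $\kappa_A=g$ by \eqref{E:coxeter}. Otherwise $G$ is a torus of dimension $2$ that acts by two characters, each of multiplicity $g$. Give weight $0$ to the identity and weight $1$ to a second basis vector of $\fz$. This shows that $\tau(G)\geq g$, so again $\kappa_A=g$. \qed

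\subsection{Proof of Theorem~\ref{T:gap}}
The first assertion is a case of Theorem~\ref{T:coxeter}. For the second, suppose that $\kappa_A<16/5$ and take a large prime $\ell$. By Theorem~\ref{T:unconditional} and \eqref{E:coxeter}, we have $2g/h_\ell<16/5$.

The representation $V=U_1\otimes\dots\otimes U_s$ of $\fs$ is irreducible, and the Weil pairing makes it symplectic. Each $U_i$ is minuscule and self-dual. Its weights are nonzero and come in opposite pairs, so $\dim U_i$ is even. Also $\dim U_i\geq h_\ell$ by Lemma~\ref{L:minuscule}. If $s\geq2$, then
\[
2g/h_\ell\geq2g/\min_i\dim U_i\geq4,
\]
except possibly when $s=2$ and both factors have dimension $2$. In that case $V$ would be orthogonal. So $s=1$.

Apart from the standard representation of $C_g$, the symplectic minuscule representations of classical type are the following \cite[Chapter~VIII, Table~1]{Bou}:
\begin{itemize}
\item $\omega_r$ for $A_{2r-1}$, with $r\geq3$ odd;
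\item the spin representation of $B_n$, with $n\geq5$ and $n\equiv1,2\pmod4$;
\item the half-spin representations of $D_n$, with $n\geq6$ and $n\equiv2\pmod4$.
\end{itemize}
The ratio of the dimension to the Coxeter number is at least $20/6$, $32/10$ and $32/10$, respectively. All three families are therefore excluded, and $\fs=\mathfrak{sp}_{2g}$. As $G$ contains the scalars, we have $G^\circ_{A,\ell}=\GSp_{2g}$. Since $G^\circ_{A,\ell}\subseteq(G_A)_{\QQ_\ell}\subseteq\GSp_{2g}$, it follows that $G_A=\GSp_{2g}$ and that the Mumford--Tate conjecture holds at $\ell$. It then holds at every prime. \qed

\subsection{Complex multiplication}\label{SS:CM}
We end with a family in which the exponent comes from $\tau$ and is usually not an integer.

\begin{prop}
If $G_A$ is a torus of dimension $g+1$, then $\kappa_A=3-2/g$.
\end{prop}
\begin{proof}
Here $A$ has complex multiplication, so the Mumford--Tate conjecture holds \cite{Poh} and $\kappa_A=\tau(G_A)$. The group $G_A$ is a maximal torus of $\GSp_{2g}$. Over $\CC$, its Lie algebra $\fz$ has a basis $1,z_1,\dots,z_g$ for which $(z_1,\dots,z_g)$ maps the $2g$ characters of $V$ to the standard basis vectors of $\CC^g$ and their negatives. Each character has multiplicity one.

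Let $c\geq0$ be a filtration of $\fz$. Adding the line $\CC\cdot1$ to each $\fz_t$ with $t\geq0$ leaves $\Delta(c)$ unchanged and does not increase $\deg c$. So we need only consider filtrations with $c(1)=0$. The group of signed permutations of the $z_i$ preserves $\Delta$ and acts irreducibly on $\fz/\CC\cdot1$. Apply Lemma~\ref{L:canonical} to $\Delta(c)-\tau'\deg c$ for each $\tau'<\tau(G_A)$. It shows that $\tau(G_A)$ is attained by the filtration with $c(1)=0$ and $c(z_i)=1$, which has degree $g$.

For this filtration, the monomials $1$, $z_1,\dots,z_g$, $z_1^2,\dots,z_{g-1}^2$ form a basis of least weight. Therefore $\tau(G_A)=(g+2(g-1))/g=3-2/g$.
\end{proof}

\end{document}
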